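\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\textbf{Remark}}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ind}{\mathbf 1}
\newcommand{\st}{\mathrm{st}}

\title[Coulomb friction in granular gases]{Coulomb friction and the failure of the sticky limit for granular gases in dimension $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Boltzmann equation for inelastic hard spheres, with a fixed restitution coefficient, as the Knudsen number tends to zero. In dimension one the limit is governed by sticky particle dynamics. We show that this fails in every dimension $d\geq2$, already for smooth planar or rotationally symmetric data with enough shear. The obstruction is a Coulomb law: the tangential impulse transmitted through the gas is at most a dimensional constant times the normal impulse, up to an error that vanishes with the Knudsen number. It holds for all such symmetric solutions with finitely many collisions. It also holds uniformly for truncated kernels, for which we construct global planar solutions with large data. The proof rests on an interaction functional evaluated on a Poisson sample of the gas.
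\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A dilute gas of frictionless inelastic spheres in $\R^d$ is described by
\begin{equation}\label{boltz}
\partial_t f_\eps+v\cdot\nabla_x f_\eps=\frac1\eps\,\Q(f_\eps,f_\eps),
\end{equation}
where $\eps\in(0,1]$ is the Knudsen number. Collisions dissipate energy, and the only equilibria of $\Q$ are Dirac masses. One therefore expects that $f_\eps\to\rho\,\delta(v-u)$ as $\eps\to0$, where
\begin{equation}\label{euler}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)=0,
\end{equation}
and that streams which meet stick together.

For $d=1$ this picture was justified by Jabin and Rey \cite{JR}. They proved that the limits of a given sequence of solutions are monokinetic, solve \eqref{euler}, and satisfy the Oleinik condition which selects the sticky dynamics. For $d\geq2$ the system \eqref{euler} is still the formal limit, and the survey \cite{CHMR} presents the determination of the true limit as a fundamental question. The rigorous results that we know in higher dimension concern nearly elastic collisions \cite{ALT}, or alignment models before shocks appear \cite{FK}.

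We prove that the sticky picture is wrong when $d\geq2$. Two streams which meet obliquely can stick only if they exchange tangential momentum. The collisions responsible for this exchange also scatter particles in the normal direction, and so create pressure. The total pressure is limited by the normal momentum available. If the impact is oblique enough, the streams must slide along each other or rebound.

That shear stress and pressure are proportional in a \emph{steady uniform} granular shear flow is well known in physics. This goes back to Bagnold \cite{Bagnold}; see \cite{SGD,daCruz} for kinetic theory and simulations. We prove a corresponding inequality for time-dependent solutions, through shocks, with no closure assumption.

\subsection{The Collision Operator}

Let $d\geq2$ and let $\alpha\in[0,1)$ be the restitution coefficient. We write $v=(v_1,v_\perp)$ and $g=v-v_*$. The velocities after a collision are
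\[
v'=v-\frac{1+\alpha}2(g\cdot n)\,n,\qquad v_*'=v_*+\frac{1+\alpha}2(g\cdot n)\,n .
\]
We denote by $\langle\cdot\rangle$ the average over $n\in\mathbb S^{d-1}$ for the probability density proportional to $|g\cdot n|$. Then
\begin{equation}\label{weakQ}
\int\Q(f,f)\,\psi\,dv=\frac12\iint b(g)\,f f_*\,\big\langle\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)\big\rangle\,dv\,dv_* .
\end{equation}
Hard spheres correspond to $b(g)=|g|$. We treat at the same time the kernels
\[
b(g)=\min\big(|g|,\ L|g_1|,\ L\big),\qquad 1\leq L\leq\infty,
\]
where $L=\infty$ stands for hard spheres.

We consider two classes of flows. In both, the space variable reduces to a scalar $x$, and \eqref{boltz} becomes
\begin{equation}\label{reduced}
\partial_tf+\mathcal Tf=\frac{a(x)}\eps\,\Q(f,f).
\end{equation}
\begin{itemize}
\item \emph{Planar flows} depend only on the first coordinate $x\in\R$. Here $\mathcal T=v_1\partial_x$ and $a=1$. We put $\chi=1$ and $R=\infty$.
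\item \emph{Rotational flows} are invariant under the rotations of a plane, and under the translations orthogonal to it. Here $x>0$ is the radius, $v_1$ and $v_2$ are the radial and azimuthal velocities, and $f$ includes the factor $2\pi x$. Given a reference radius $R$, we absorb $2\pi R$ into $\eps$, so that
\[
\mathcal Tf=v_1\partial_xf+\partial_{v_1}\Big(\frac{v_2^2}xf\Big)-\partial_{v_2}\Big(\frac{v_1v_2}xf\Big),\qquad a=\frac Rx .
\]
We fix a cutoff $0\leq\chi(x)\leq1$ supported in $[R/2,2R]$, equal to $1$ on $[3R/4,3R/2]$, with $|\chi'|\leq 8/R$.
\end{itemize}
In both cases $\frac12\leq a\leq2$ on the support of $\chi$, and the flow $S_t$ of free transport preserves $dx\,dv$.

By a \emph{solution} on $[0,T]$ with energy at most $E$ we mean a function $f\geq0$ of mass $1$ with the following three properties. The number of collisions is finite, that is $a\,b\,ff_*\in L^1(dt\,dx\,dv\,dv_*)$. Equation \eqref{reduced} holds along almost every characteristic. Finally, for every $t$,
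\begin{equation}\label{energy}
\iint|v|^2f(t)\,dx\,dv+\frac{1-\alpha^2}{2(d+1)\,\eps}\int_0^t\!\!\iiint a\,b\,|g|^2ff_*\leq E .
\end{equation}
Classical solutions with enough decay have these properties. No bound that is uniform in $\eps$ is assumed, except on $E$.

Global solutions of the inelastic equation are known near vacuum \cite{Alonso} and, for small data, in dimension one \cite{BP}. For large planar data and \emph{elastic} collisions we refer to \cite{BCP} for truncated kernels and to the recent work \cite{Zhu} for hard spheres. We prove the following in Section \ref{secexist}.

\begin{proposition}\label{exist}
Let $L<\infty$. For every $\eps$, every $\alpha\in[0,1)$ and every probability density $f^0$ with finite energy, there is a planar solution on $[0,\infty)$ with initial datum $f^0$.
\end{proposition}

\subsection{Pressureless Euler: The Sticky Solution}

In several dimensions, sticky solutions of \eqref{euler} may fail to exist or to be unique \cite{BN}. For planar data there is no such difficulty, and the solution is explicit \cite{BG,NS}. Let $X^0(m)$, $0<m<1$, be the quantile function of the initial density $\rho^0$, and let $U^0=u^0\circ X^0$. We assume that both belong to $L^2(0,1)$.

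The position $X^\st(t,\cdot)$ is the derivative of the convex envelope of $m\mapsto\int_0^m(X^0+tU_1^0)$. The maximal open intervals on which it is constant are the \emph{clusters}, or delta shocks. The velocity $U^\st(t,\cdot)$ is the mean of $U^0$ on each cluster, and equals $U^0$ elsewhere. By \cite{NS}, the map $t\mapsto X^\st(t)\in L^2$ is Lipschitz, with right derivative $U^\st_1(t)$ at every $t$. We write $f^\st(t)$ for the image of $dm$ under $(X^\st,U^\st)(t)$, and $\rho^\st(t)$ for its spatial marginal.

Let $m$ belong to a cluster $(m_-,m_+)$ with velocity $\bar U$ at time $t$. The mass to the right of $m$ has then received the impulse
\begin{equation}\label{defD}
D(t,m)=\int_m^1\big(U^\st(t)-U^0\big)=\int_{m_-}^m\big(U^0-\bar U\big)\in\R^d .
\end{equation}
The sticky dynamics puts no restriction on the direction of $D$, apart from $D_1\geq0$.

\subsection{Main Results}

For a solution $f$, let $M(t,x)$ be the mass to the left of $x$, and set
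\[
P(t,m)=\iint_{M(t,x)>m}\chi(x)\,v\,f(t,x,v)\,dx\,dv .
\]
For planar flows this is the momentum of the rightmost mass $1-m$. Our first theorem says that it moves inside a friction cone.

\begin{theorem}[Coulomb's law]\label{coulomb}
There are constants $\mu$ and $C$, depending only on $d$, such that every planar or rotational solution satisfies, for all $m\in(0,1)$ and $t_1\leq t_2$,
\begin{multline*}
|P_\perp(t_2,m)-P_\perp(t_1,m)|\leq\mu\,\big(P_1(t_2,m)-P_1(t_1,m)\big)\\
+C\Big(\eps^{1/4}\sqrt E+\frac E{(1-\alpha)L}+\frac{(t_2-t_1)E}R\Big).
\end{multline*}
For planar flows of hard spheres the error is just $C\eps^{1/4}\sqrt E$, uniformly in time and in $\alpha$.
\end{theorem}

In the next three statements $\alpha$ is fixed and $L=L_\eps\to\infty$, the choice $L_\eps=\infty$ being allowed. The solutions $f_\eps$ are defined on $[0,T]$ and have energy at most $E$. They share the same initial density $\rho^0$, with $\int x^2\rho^0<\infty$, and the same initial mean velocity $u^0$. This covers both a fixed initial datum and data whose temperature tends to zero.

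\begin{theorem}[The planar limit]\label{limit}
Every sequence of planar solutions with $\eps\to0$ has a subsequence such that $f_\eps(t)\rightharpoonup f(t)$ for every $t$. The density and momentum of $f(t)$ are the images of $dm$ and $U(t,m)\,dm$ under a nondecreasing map $X(t,\cdot)$, where $(X,U)(0)=(X^0,U^0)$ and
\begin{equation}\label{friction}
\partial_tX=U_1,\qquad\partial_tU+\partial_m\sigma=0,\qquad|\sigma_\perp|\leq\mu\,\sigma_1,
\end{equation}
for some $\R^d$-valued measure $\sigma$. Moreover, for every Borel set $B\subset\R$ and every $c\in\R^d$,
\begin{equation}\label{jensen}
\iint_{x\in B}|v-c|^2f(t,dx,dv)\geq\int_{X(t,m)\in B}|U(t,m)-c|^2\,dm .
\end{equation}
\end{theorem}

\begin{theorem}[Failure of the sticky limit]\label{fail}
Let $f$ be any limit given by Theorem \ref{limit}, and let $\rho$ be its density.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $e:=|D_\perp(t,m)|-\mu D_1(t,m)>0$ for some $m$ in a cluster at time $t$. Then $f(t)\neq f^\st(t)$. If $\rho=\rho^\st$ on $[t,t']$ for some $t'>t$, then $f(t)$ is not monokinetic. More precisely, its mean velocity at the position $x_0$ of the cluster is $\bar U$, and
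\[
\iint_{x=x_0}|v-\bar U|^2f(t,dx,dv)\geq e^2 .
\]
\item Let $\rho^0$ be supported on a compact interval, and continuous and positive in its interior. Let $u^0$ be $C^1$ on this interval. Suppose that $\partial_xu_1^0$ has a negative minimum $-1/t_*$, attained only at an interior point $x_*$, and that
\[
|\partial_xu_\perp^0(x_*)|>\mu\,|\partial_xu_1^0(x_*)| .
\]
Then (i) applies at every time $t>t_*$ close enough to the first shock time $t_*$.
\item Let $\int x\rho^0=0$ and $u^0(x)=x\,(-1,\gamma,0,\dots,0)$ with $\gamma>\mu$. The sticky solution is at rest for $t\geq1$. In contrast, whatever $T$ is,
\[
\liminf_{\eps\to0}\ \inf_t\iint|v|^2f_\eps(t)\geq\frac{(\gamma-\mu)^2}{1+\mu^2}\Big(\int_{1/2}^1X^0\Big)^2>0,
\]
and the energy of $f(t)$ obeys the same lower bound.
\end{enumerate}
\end{theorem}

In a planar flow, sliding need not affect the density. In a rotational flow it does, through the centrifugal force. In the spirit of \cite{BGSW}, we call \emph{sticky flow} a pair $(X,U)$ with the following properties. The radius $X(t,m)>0$ is nondecreasing in $m$, uniformly Lipschitz in $t$, and equal to $X^0$ at $t=0$. Its clusters never split, and $\partial_tX=U_1$. Finally $U_1$ and $XU_2$ are the cluster averages of
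\[
U_1^0+\int_0^t\frac{U_2^2}X\,dt'\qquad\text{and}\qquad X^0U_2^0 .
\]

\begin{theorem}[Failure for the density]\label{ring}
Let $\bar\rho$ be a smooth even probability density supported in $[-1,1]$, and fix $\gamma>\mu$ and $E$. Consider rotational solutions on $[0,3]$ with
\[
\rho^0(x)=\bar\rho(x-R),\qquad u^0(x)=(x-R)\,(-1,\gamma,0,\dots,0).
\]
If $R$ is large enough, then no sequence of densities $\rho_\eps$ with $\eps\to0$ converges weakly, at the three times $t=2,\frac52,3$, to the density of a sticky flow.
\end{theorem}

For $d=2$ these data have finite mass and compact spatial support in the plane.

\begin{remark}
The time $t_*$ in (ii) is sharp. Before $t_*$, let $u$ be the classical solution of $\partial_tu+u_1\partial_xu=0$. The usual relative energy computation, as in \cite{FK}, bounds $\iint|v-u|^2f_\eps(t)$ by its initial value times $\exp(2\int_0^t\|\partial_xu\|_\infty)$. So data whose temperature tends to zero do converge to $f^\st$ for $t<t_*$. Since the Oleinik condition selects $\rho^\st$ \cite{BJ,HW}, statement (i) explains why the conclusions of \cite{JR} cannot all persist after $t_*$.
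\end{remark}

\begin{remark}
We do not prove global existence for $L=\infty$ or for rotational flows. In those cases our theorems, like that of \cite{JR}, concern any given family of solutions: either the solutions cease to exist, or they do not converge to the sticky solution. For planar flows with finite $L_\eps$, tending to infinity as fast as one likes, Proposition \ref{exist} removes this alternative. Our constant $\mu$ is far from optimal. Also, \eqref{friction} does not determine the limit, and we do not decide between sliding and rebound.
\end{remark}

The normal impulse is essentially the integral of $g_1^2ff_*$. This quantity is controlled by the functional of Bony \cite{Bony}, which was used in \cite{Cerc,BCP} and reworked in \cite{JR}. The tangential impulse is the integral of $g_1g_\perp ff_*$. The whole difficulty thus lies with the \emph{grazing} pairs, for which $|g_1|\ll|g|$. The dissipation in \eqref{energy} does not control them, since the temperature in a delta shock may be arbitrarily small, and there is no $H$ theorem.

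We sample about one particle per mean free path, and look for a monotone function of the ordered sequence of sampled velocities. This reduces Theorem \ref{coulomb} to the construction of one explicit function with a separate convexity property, somewhat as in Burkholder's approach to martingale inequalities \cite{Burk}. Section \ref{secfunc} carries this out, and Section \ref{sechydro} deduces the other three theorems.

\section{A Monotone Functional: Proof of Theorem \ref{coulomb}}\label{secfunc}

\subsection{Basic Definitions}

Fix a unit vector $\omega\perp e_1$ and a number $\kappa\in(0,1]$, to be chosen later. Set
\[
\Pi v=(v_1,\ \kappa\,\omega\cdot v)\in\R^2 .
\]
At time $t$, draw a Poisson point process with intensity $\eps^{-1}f(t)\,dx\,dv$, and denote the expectation by $\EE_t$. Number its points $(x^i,v^i)$, $i=1,2,\dots$, from left to right, and put
\[
w^i=(\xi^i,y^i)=\chi(x^i)\,\Pi v^i .
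\]
For all other $i\in\Z$ put $w^i=0$.

Let $F$ be a function of the sequence $w$. Given $x$, we write $F[v]$ for its value when the point $(x,v)$ is added to the sample. We write $F[v,v_*]$ for its value when $(x,v)$ and $(x,v_*)$ are both added, in this order.

\begin{lemma}\label{sampling}
Suppose that $F(0)=0$ and that $F$ is $C_F$-Lipschitz in each $w^i$. Then
\[
\EE_{t_2}F-\EE_{t_1}F=\frac1{\eps^2}\int_{t_1}^{t_2}\!\!\iiint_{g_1>0}\EE_t[\mathcal IF]\,ff_*\,dv\,dv_*\,dx\,dt+O\Big(\frac{C_F(t_2-t_1)E}{\eps R}\Big),
\]
where
\[
\mathcal IF=g_1\big(F[v_*,v]-F[v,v_*]\big)+a\,b\,\big\langle F[v']+F[v_*']-F[v]-F[v_*]\big\rangle .
\]
\end{lemma}

\begin{proof}
We first replace each $w^i$ by its projection on a large ball. The value $F_j$ of $F$ on samples of $j$ points is then bounded by a multiple of $j$, and
\[
\EE_tF=\sum_{j\geq0}\frac{e^{-1/\eps}}{\eps^j\,j!}\int F_j(S_tz^1,\dots,S_tz^j)\prod_{i=1}^jf(t,S_tz^i)\,dz^1\cdots dz^j .
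\]
For almost every $(z^i)$ the product is absolutely continuous in $t$. The first factor is piecewise Lipschitz in $t$, and jumps only when two points cross. Each pair crosses at most twice, and no two crossings are simultaneous. The product rule gives three contributions.

The derivative of the product gives the collision term of $\mathcal IF$, by \eqref{weakQ} and the symmetry between $v$ and $v_*$. The jumps give the other term of $\mathcal IF$, by the area formula
\begin{equation}\label{area}
\iint\sum_{t:\ x(t)=x_*(t)}H(t,S_tz,S_tz_*)\,dz\,dz_*=\iiiint|g_1|\,H(t,x,v,x,v_*)\,dv\,dv_*\,dx\,dt .
\end{equation}
Between crossings, $w^i$ changes at a rate at most $C|v^i|^2/R$. This gives the error term.

Finally $|\mathcal IF|\leq CC_F\,a\,b\,(|g|+|g|^2)$, since $|g_1|\leq b\,(1+|g|)$ and $\chi\leq2a$. This bound is integrable against $ff_*$, so the projection can be removed by dominated convergence.
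\end{proof}

We now define our functional. Let $\delta=1/10$. The \emph{gap} $k$ lies between the points $k$ and $k+1$. We attach to it the quantities
\begin{gather*}
p_k=\xi^{k+1}-\xi^k,\qquad q_k=y^{k+1}-y^k,\qquad h_k=\min(|p_{k-1}|,|p_{k+1}|),\\
r_k=(|p_k|-\delta h_k)_+,\qquad\ell_k=\delta\,(\delta h_k-|p_k|)_+,\qquad c_k=\max\big(-\ell_k,\min(q_k,\ell_k)\big).
\end{gather*}
The modified tangential velocities and their gaps are
\[
\tilde y^k=y^k+\frac{c_k-c_{k-1}}2,\qquad s_k=\tilde y^{k+1}-\tilde y^k=q_k-c_k+\frac{c_{k-1}+c_{k+1}}2 .
\]
We call the gap $k$ \emph{short} if $|p_k|<\delta h_k$, and \emph{long} otherwise. A long gap has $\ell_k=c_k=0$. If the gap $k$ is short, then the gaps $k\pm1$ are long, and
\begin{equation}\label{short}
r_k=0,\qquad|s_k|=(|q_k|-\ell_k)_+,\qquad r_{k\pm1}\geq|p_{k\pm1}|/2>0 .
\end{equation}
Thus two neighbours receive the same $\tilde y$ when their velocities are much closer to each other than to those of the next points.

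For $r\geq0$ and $s\in\R$ let
\[
N(r,s)=\begin{cases}2r&\text{if }|s|\leq r,\\ |s|+r^2/|s|&\text{if }|s|>r.\end{cases}
\]
This function is convex, Lipschitz, and $C^1$ away from the origin. For $|s|>r$,
\begin{equation}\label{hessN}
|\partial_sN|=1-\frac{r^2}{s^2},\qquad D^2N=\frac2{|s|}\Big(dr-\frac rs\,ds\Big)^2 .
\end{equation}
Fix a smooth function $\zeta$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty]$. Put $N_k=N(r_k,s_k)$, $\zeta_k=\zeta(r_k/|s_k|)$ and
\[
Z_k=\zeta_k\,\zeta_{k+1}\,\frac{|s_k|\,|s_{k+1}|}{|s_k|+|s_{k+1}|},
\]
with $Z_k=0$ if $s_ks_{k+1}=0$. This is a Lipschitz function of $(r_k,s_k,r_{k+1},s_{k+1})$. We also need a convex function of the normal velocities alone:
\begin{align*}
V_k={}&|p_k|+\sum_\pm\big(|p_{k-1}\pm p_{k+1}|+|p_k\pm\delta p_{k-1}|+|p_k\pm\delta p_{k+1}|\big)\\
&+\sum_{k-1\leq i<j<l\leq k+2}\big((\xi^i-\xi^j)^2+(\xi^j-\xi^l)^2+(\xi^l-\xi^i)^2\big)^{1/2}.
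\end{align*}

Let $k_0\in\Z$, $\eta\in(0,1)$ and $\Lambda\geq1$. Let $(\varphi_k)$ be the probability on $\Z$ proportional to $e^{-\eta^2|k-k_0|}$, and let $\Phi_i=\sum_{k<i}\varphi_k$. From now on,
\begin{equation}\label{defF}
F(w)=\eta^2\sum_i\Phi_i\,\tilde y^i+\sum_k\varphi_k\,\big(N_k+\eta Z_k+\Lambda V_k\big).
\end{equation}
The first sum measures the tangential momentum to the right of the point $k_0$. Using $\tilde y$ instead of $y$ hides the crossings that we cannot estimate. The second sum restores the convexity lost in this operation.

We record two facts. First, $F$ depends on $y$ only through $\tilde y$. Second, since $\sum\Phi_i\tilde y^i=\sum\Phi_iy^i-\frac12\sum\varphi_kc_k$,
\begin{equation}\label{lip}
F-\eta^2\sum_i\Phi_iy^i\quad\text{vanishes at $0$ and is $C\varphi_i$-Lipschitz in $w^i$.}
\end{equation}
If the terms $\Lambda V_k$ are left out, the constant in \eqref{lip} is absolute.

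\subsection{Convexity Properties}

\begin{proposition}\label{convex}
There are absolute constants $\eta$, $\Lambda$ and $K\geq1$ with the following property. Fix $i$ and all the $w^j$ with $j\neq i$, and let $G(\xi,y)$ be $F$ as a function of $w^i$. Then, in the sense of measures and for each entry of the Hessian,
\begin{equation}\label{cone}
|D^2G|\leq K\,\partial_\xi^2G .
\end{equation}
Moreover $\partial_\xi^2G$ has mass at least $\varphi_i$ per unit length on each of the lines $\xi=\xi^{i\pm1}$.
\end{proposition}

\begin{proof}
Both conclusions are stable under locally uniform limits, so we may take the $w^j$ near the index $i$ in general position. In this proof $c$ and $C$ do not depend on $\eta$ or $\Lambda$. Only indices within a bounded distance of $i$ matter, and their weights are comparable to $\varphi_i$.

Finitely many lines cut the plane into cells on which all the $r_k,\ell_k,c_k,s_k$ are affine, each gap is either short or long, and $G$ is smooth. The gradient of $G$ can jump only on two kinds of edges:
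\begin{itemize}
\item \emph{normal walls}, where one of the linear forms in the first line of $V_k$ vanishes;
\item \emph{threshold walls}, where $|q_k|=\ell_k>0$.
\end{itemize}
In general position a threshold wall shares no segment with another wall. We examine the cells and the two kinds of walls in turn.

\medskip
\noindent{\bf Step 1: Inside a cell.} Let
\[
\mathcal A=\partial_\xi^2\sum_k\varphi_k(N_k+V_k),
\]
which is a sum of nonnegative terms. For a long gap put $W_k=|s_k|^{-1}\ind_{r_k<|s_k|}$. We say that a long gap \emph{moves} if $(r_k,s_k)$ is not constant on the cell, and that a short gap moves if $(q_k,\ell_k)$ is not constant.

\emph{Claim A. Suppose that a short gap $j$ moves, and let $j'=j\pm1$. If $i$ is not the endpoint of the gap $j'$ lying outside the gap $j$, then $\mathcal A\geq c\varphi_iW_{j'}$.}

By symmetry take $j'=j+1$. Then either $i\in\{j,j+1\}$, or $i=j-1$ and $|p_{j-1}|\leq|p_{j+1}|$. Consider the triple $\{j,j+1,j+2\}$ in the first case, and $\{j-1,j+1,j+2\}$ in the second. Its normal velocities differ by at most $3|p_{j'}|$. The two of them other than $\xi^i$ differ by some $\Delta\geq|p_{j'}|/2$. If $\Theta$ is the square root attached to this triple in $V_j$, then $\partial_\xi^2\Theta=3\Delta^2/\Theta^3\geq c/|p_{j'}|$. Since $W_{j'}\leq2/|p_{j'}|$ by \eqref{short}, the claim follows.

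\emph{Claim B. If a long gap $k$ moves, then $\mathcal A\geq c\varphi_iW_k$.}

If $i\in\{k,k+1\}$, then $|\partial_\xi r_k|\geq1-\delta$ and $|\partial_\xi s_k|\leq\delta(1+\delta)$, so \eqref{hessN} gives $\partial_\xi^2N_k\geq W_k/2$. Otherwise we may assume by symmetry that $i\leq k-1$. If the gap $k-1$ is long, then $s_k$ is constant and $|\partial_\xi r_k|=\delta$, so that $\partial_\xi^2N_k=2\delta^2W_k$. If the gap $k-1$ is short, then it moves, and Claim A applies.

For a short gap, $N_k=|s_k|$ is affine on the cell. Claim B therefore gives $\varphi_k|D^2N_k|\leq C\mathcal A$ for every $k$.

Next consider $Z_k$, at a point where $r\leq|s|/2$ for both of its gaps; it vanishes elsewhere. At most one of these two gaps is short. The second derivatives of $Z_k$ in the variables $(r_j,s_j)$ of a long gap are $O(W_j)$. The mixed derivatives between the two gaps are $O((|s_k|+|s_{k+1}|)^{-1})$, and they contribute only if both gaps move. Claim B controls all these terms. If one gap $j$ is short, then $r_j=0$, and the second derivative in $s_j$ is $O(W_{j'})$, where $j'$ is the other gap. It contributes only if the gap $j$ moves. In that case either Claim A applies, or $i$ is an endpoint of the gap $j'$ and Claim B applies. Hence $\varphi_k|D^2Z_k|\leq C\mathcal A$.

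The first sum in \eqref{defF} is affine on the cell, and $V_k$ does not depend on $y$. So, for $\eta$ small,
\[
\partial_\xi^2G\geq\tfrac12\mathcal A+(\Lambda-1)\,\partial_\xi^2\sum_k\varphi_kV_k,
\]
and \eqref{cone} holds in the cell. Since $\partial_\xi G$ is bounded, it follows that $D^2G$ is locally integrable up to the boundary of the cell. The distributional Hessian is thus the sum of these parts and of the jumps across the walls.

\medskip
\noindent{\bf Step 2: Threshold walls.} Near a point of such a wall which lies on no other wall, the gap $k$ is short and $B=|q_k|-\ell_k$ is affine. Put $\lambda=|s_k|=B_+$. Then $c_k=q_k-\lambda\operatorname{sgn}q_k$, and each of $s_{k\pm1}$ is an affine function minus $\frac\lambda2\operatorname{sgn}q_k$. Since $r_{k\pm1}>0$, we can write $G=\Gamma(\xi,y,\lambda)$ with $\Gamma$ of class $C^1$ up to $\lambda=0$. The wall contributes to $D^2G$ the line density
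\[
\partial_\lambda\Gamma(\xi,y,0)\,\frac{\nabla B\otimes\nabla B}{|\nabla B|}.
\]
If $i\in\{k,k+1\}$, then $|\partial_yB|=1$ and $|\partial_\xi B|\geq\delta(1-\delta)$. Otherwise $\partial_yB=0$. So \eqref{cone} holds on the wall as soon as $\partial_\lambda\Gamma\geq0$ there.

At $\lambda=0$ the derivatives in $\lambda$ of $N_k$, $Z_{k-1}$ and $Z_k$ are $1$, $\zeta_{k-1}$ and $\zeta_{k+1}$. For $j=k\pm1$, let $Z^{(j)}$ be the other term $Z$ which involves the gap $j$. All the weights that occur are $\varphi_k(1+O(\eta^2))$. Therefore
\[
\frac{\partial_\lambda\Gamma}{\varphi_k}\geq\sum_{j=k\pm1}\Big[\frac12+\eta\,\zeta_j-\frac12|\partial_sN(r_j,s_j)|-\frac\eta2|\partial_{s_j}Z^{(j)}|\Big]-C\eta^2 .
\]
If $r_j\leq|s_j|/4$, then $\zeta_j=1$ and both derivatives are at most $1$ in absolute value, so the bracket is at least $\eta/2$. Otherwise $|\partial_sN|\leq15/16$, and the bracket is at least $\frac1{32}-C\eta\geq\eta/2$. Thus $\partial_\lambda\Gamma\geq\varphi_k(\eta-C\eta^2)\geq0$ for small $\eta$. We now fix $\eta$.

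\medskip
\noindent{\bf Step 3: Normal walls.} These are lines $\xi=\text{const}$, so only $\partial_\xi G$ can jump. The terms $\Lambda V_k$ produce a jump of at least $c\Lambda\varphi_i$. By \eqref{lip}, the other terms produce a jump of size at most $C\varphi_i$. For $\Lambda$ large the total jump is at least $\varphi_i$. As the lines $\xi=\xi^{i\pm1}$ are normal walls, the proof is complete.
\end{proof}

A collision within a grazing pair spreads the normal velocities, and \eqref{cone} ensures that this increases $G$.

\begin{lemma}\label{graze}
There are $\varrho,\theta,\kappa_0,c_*>0$, depending only on $d$, with the following property. Let $G$ be as in Proposition \ref{convex}, and let $h$ be the distance from $(v_1+v_{*1})/2$ to the nearer of $\xi^{i\pm1}$. If $\kappa\leq\kappa_0$ and $|g_1|\leq\theta|g|$, then
\[
\big\langle G(\Pi v')+G(\Pi v_*')-G(\Pi v)-G(\Pi v_*)\big\rangle\geq c_*\,\varphi_i\,|g|\,\ind_{h\leq\varrho|g|}.
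\]
\end{lemma}

\begin{proof}
Inequality \eqref{cone} is preserved by mollification, translation and dilation. We may therefore assume that $G$ is smooth, that $v=-v_*=g/2$, and that $|g|=1$. By conservation of momentum we may subtract from $G$ its tangent plane at $0$.

Define the unit vector $n_0\perp g$ by $e_1=\sqrt{1-g_1^2}\,n_0+g_1g$. Write $v'=-v_*'=z+\beta n_0$ with $z\perp n_0$. Then $|z|\leq\frac12$ and $|z_1|=|g_1\,z\cdot g|\leq\theta$. The law of $(z,\beta)$ is invariant under $\beta\to-\beta$. Since $|\beta|\geq\frac12|g\cdot n|\,|n_0\cdot n|$, there is $\beta_0\in(0,\frac12]$, depending only on $d$, such that $|\beta|\geq\beta_0$ with probability at least $\frac12$. We take $\varrho=\beta_0/10$, and require that $\theta\leq\varrho$ and $K\kappa\leq\varrho$.

Let $H=\partial_\xi G$ and $\Omega=H(2\varrho,0)-H(-2\varrho,0)\geq0$. Since $|\partial_yH|\leq K\partial_\xi H$,
\begin{equation}\label{sandwich}
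H(\xi-K|y|,0)\leq H(\xi,y)\leq H(\xi+K|y|,0).
\end{equation}
On the rectangle $|\xi|\leq\varrho$, $|y|\leq\varrho/K$, the oscillation of $H$ is thus at most $\Omega$. By \eqref{cone}, the variation of $\partial_yG$ along a horizontal segment of the rectangle is at most $K\Omega$. Its variation along a vertical segment, averaged over $\xi$, is at most $(2\varrho)^{-1}\iint K\partial_\xi H\leq\Omega$. Hence the oscillation of $\partial_yG$ is at most $3K\Omega$, and $|G|\leq(|\xi|+3K|y|)\,\Omega$ on the rectangle. In particular
\begin{equation}\label{center}
|G(\pm\Pi z)|\leq(\theta+3K\kappa)\,\Omega,\qquad|G(\pm\Pi g/2)|\leq(\theta+3K\kappa)\,\Omega .
\end{equation}

Let $\nu=\Pi n_0$, so that $0.99\leq\nu_1\leq1$ and $K|\nu_2|\leq1/20$. By \eqref{cone},
\[
D^2G[\nu,\nu]\geq\tfrac12\partial_\xi^2G\geq\tfrac14\,|\nu\cdot\nabla H| .
\]
The second difference $G(\Pi z+\beta\nu)+G(\Pi z-\beta\nu)-2G(\Pi z)$ is therefore nonnegative. When $|\beta|\geq\beta_0$ it is at least
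\[
\frac{\beta_0}8\Big[H\Big(\Pi z+\frac{\beta_0}2\nu\Big)-H\Big(\Pi z-\frac{\beta_0}2\nu\Big)\Big]\geq\frac{\beta_0}8\,\Omega,
\]
by \eqref{sandwich}. The same holds with $-z$ in place of $z$. Together with \eqref{center}, this bounds the average in the statement from below by
\[
\Big(\frac{\beta_0}{16}-4(\theta+3K\kappa)\Big)\Omega\geq\frac{\beta_0}{32}\,\Omega,
\]
if $\theta$ and $\kappa_0$ are small. Finally, if $h\leq\varrho$, the last assertion of Proposition \ref{convex} gives $\Omega\geq\varphi_i$ for every fine enough mollification.
\end{proof}

\subsection{The Friction Inequality}

\begin{proof}[Proof of Theorem \ref{coulomb}]
Take $k_0=\lceil m/\eps\rceil$.

\medskip
\noindent{\bf Step 1: Crossings.} Fix a sample, a position $x$, and velocities $v,v_*$ with $g_1>0$. Let $k-1$ be the number of sample points to the left of $x$, and write $\chi=\chi(x)$. A single added point has index $k$, and an added pair has indices $k,k+1$. In both cases the two neighbours are the same. Let $h$ be the distance from $\chi\,(v_1+v_{*1})/2$ to the nearer of their $\xi$-coordinates. We claim that, if $\kappa\leq\delta^2\varrho$,
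\begin{equation}\label{swap}
\big|F[v_*,v]-F[v,v_*]\big|\leq C_1\varphi_k\,\chi\,\big(g_1+\kappa|g|\,\ind_{h\leq\varrho\chi|g|}\big),
\end{equation}
with $C_1$ independent of $\kappa$.

In both sequences, replace $\xi^k$ and $\xi^{k+1}$ by their mean. By \eqref{lip} this costs at most $C\varphi_k\chi g_1$. The two sequences now differ only by the exchange of $y^k$ and $y^{k+1}$. Since $\Phi_{k+1}-\Phi_k=\varphi_k$, this exchange changes $F$ by at most $C\varphi_k\chi\kappa|g|$. Furthermore we now have $p_k=0$, so that $\ell_k=\delta^2h$ and $c_{k\pm1}=0$. If $h>\varrho\chi|g|$, then $|q_k|\leq\ell_k$, and both $\tilde y^k$ and $\tilde y^{k+1}$ equal $(y^k+y^{k+1})/2$. The exchange then leaves $\tilde y$, and hence $F$, unchanged. This proves \eqref{swap}.

\medskip
\noindent{\bf Step 2: Monotonicity.} Fix $\kappa=\min\big(\kappa_0,\delta^2\varrho,c_*/(2C_1)\big)$.

Suppose first that $g_1\leq\theta|g|$. We apply Lemma \ref{graze} to the velocities $\chi v$ and $\chi v_*$. The collision term of $\mathcal IF$ is then at least
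\[
\tfrac12\,b\,c_*\varphi_k\,\chi|g|\,\ind_{h\leq\varrho\chi|g|}.
\]
If $g_1\leq L$, then $b\geq g_1$, so this absorbs $g_1$ times the last term of \eqref{swap}. If $g_1>L$, we use $g_1|g|\leq b|g|^2/L$ instead.

Suppose next that $g_1>\theta|g|$. By \eqref{swap}, \eqref{lip} and the conservation of momentum,
\[
|\mathcal IF|\leq C\varphi_k\chi|g|^2\leq C\theta^{-2}\varphi_k\chi g_1^2 .
\]

In all cases, for some $A$ depending only on $d$,
\[
\mathcal IF\geq-A\varphi_k\chi g_1^2-C\,a\,b\,|g|^2/L .
\]
On the other hand $\mathcal I\big(\sum_i\Phi_i\xi^i\big)=\varphi_k\chi g_1^2$. Let $\mathcal F=F+A\sum_i\Phi_i\xi^i$. Lemma \ref{sampling} and \eqref{energy} give
\begin{equation}\label{mono}
\eps\,\EE_{t_2}\mathcal F-\eps\,\EE_{t_1}\mathcal F\geq-C\Big(\frac E{(1-\alpha)L}+\frac{(t_2-t_1)E}R\Big).
\end{equation}

\medskip
\noindent{\bf Step 3: Identification.} For $m'\in(0,1)$, let $J$ be a Poisson variable with mean $m'/\eps$. Put $\bar\Phi(m')=\EE\,\Phi_{J+1}$ and $\bar\varphi(m')=\EE\,\varphi_{J+1}$. By the Mecke formula for Poisson processes,
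\[
\eps\,\EE_t\sum_i\Phi_iw^i=\iint\bar\Phi(M)\,\chi\,\Pi v\,f,\qquad
\eps\,\EE_t\sum_i\varphi_i|w^i|=\iint\bar\varphi(M)\,\chi\,|\Pi v|\,f .
\]
Let $J'$ be independent of $J$, with law $(\varphi_k)$. Then $\bar\Phi=\mathbb P(J'\leq J)$ and $\bar\varphi=\mathbb P(J'=J+1)$. Moreover $\eps(J-J')-(m'-m)$ has second moment at most $C\eps$. By Chebyshev's inequality,
\[
|\bar\Phi(m')-\ind_{m'>m}|+\bar\varphi(m')\leq C\min\big(1,\ \eps/|m'-m|^2\big).
\]
The right-hand side has norm at most $C\eps^{1/4}$ in $L^2(dm')$, and $M(t,x)$ is uniformly distributed on $(0,1)$ under $f(t)$. By \eqref{lip} and the Cauchy--Schwarz inequality,
\[
\big|\eps\,\EE_t\mathcal F-A\,P_1(t,m)-\eta^2\kappa\,\omega\cdot P(t,m)\big|\leq C\eps^{1/4}\sqrt E .
\]
We insert this in \eqref{mono} and choose $\omega$ opposite to $P_\perp(t_2,m)-P_\perp(t_1,m)$. The theorem follows, with $\mu=A/(\eta^2\kappa)$.
\end{proof}

\section{Hydrodynamic Limit: Proofs of Theorems \ref{limit}, \ref{fail} and \ref{ring}}\label{sechydro}

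\subsection{The General Planar Limit}

\begin{proof}[Proof of Theorem \ref{limit}]
Let $X_\eps(t,\cdot)$ be the quantile function of $\rho_\eps(t)$, and let $U_\eps=u_\eps\circ X_\eps$, where $u_\eps$ is the mean velocity. Then $\|U_\eps(t)\|_{L^2}^2\leq E$ and $P_\eps(t,m)=\int_m^1U_\eps(t)$. We have
\[
\int_m^1X_\eps=\min_{c\in\R}\Big\{(1-m)\,c+\int(x-c)_+\,\rho_\eps\,dx\Big\},
\]
and the minimum is attained at $c=X_\eps(t,m)$. By the continuity equation, this Lipschitz function of $t$ has derivative $P_{\eps,1}(t,m)$. Thus $\partial_tX_\eps=U_{\eps,1}$.

\medskip
\noindent{\bf Step 1: Compactness.} The $X_\eps$ are monotone in $m$, bounded in $L^2$, and uniformly Lipschitz in $t$ with values in $L^2$. A subsequence therefore converges in $C([0,T];L^1)$ to some $X$.

By Theorem \ref{coulomb}, for $j\geq2$ each function $t\mapsto(\mu P_{\eps,1}\pm P_{\eps,j})(t,m)$ is uniformly within $o(1)$ of a bounded nondecreasing function. These functions are also uniformly H\"older continuous in $m$. By Helly's theorem we may assume that $P_\eps\to P$ at every $(t,m)$. Then $U_\eps(t)\rightharpoonup U(t)=-\partial_mP(t)$ in $L^2$ for every $t$.

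For $\psi\in C_c^2$, the bracket in \eqref{weakQ} is $O(|g|^2)$. By \eqref{energy}, the functions $t\mapsto\iint\psi f_\eps(t)$ have uniformly bounded variation. Helly's theorem and the bounds on second moments give a further subsequence with $f_\eps(t)\rightharpoonup f(t)$ for every $t$. The convergence holds against all continuous functions of linear growth, which identifies the density and momentum of $f$.

\medskip
\noindent{\bf Step 2: The limit system.} In the limit $\partial_tX=U_1$ and, for $t_1\leq t_2$,
\begin{equation}\label{conelimit}
|P_\perp(t_2,m)-P_\perp(t_1,m)|\leq\mu\,\big(P_1(t_2,m)-P_1(t_1,m)\big).
\end{equation}
This is \eqref{friction}, with $\sigma=\partial_tP$.

Let $\vartheta(x)\geq0$ be bounded and continuous, and let $\psi(v)\geq0$ be convex and Lipschitz. Jensen's inequality gives $\iint\vartheta\psi f_\eps\geq\int\vartheta(X_\eps)\psi(U_\eps)\,dm$. This passes to the limit by weak lower semicontinuity. The result is an inequality between measures in $x$, and letting $\psi$ increase to $|v-c|^2$ gives \eqref{jensen}.
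\end{proof}

\subsection{Proof of Theorem \ref{fail}}

Write $P^\st(t,m)=\int_m^1U^\st(t)$. By \eqref{defD}, $P^\st(t,m)-P(0,m)=D(t,m)$. At the ends of the cluster, $P^\st(t,m_\pm)=P(0,m_\pm)$.

\medskip
\noindent{\bf Proof of (i).} Suppose that $f(t)=f^\st(t)$. Then $X(t)=X^\st(t)$, and the momenta to the right of $x_0$ agree. By \eqref{jensen}, $U(t)=\bar U$ on the cluster. Hence $P(t,m)=P^\st(t,m)$, which contradicts \eqref{conelimit} between the times $0$ and $t$.

Suppose now that $\rho=\rho^\st$ on $[t,t']$. For each $m'$, the function $P_1(\cdot,m')$ is nondecreasing by \eqref{conelimit}, and it is the time derivative of $\int_{m'}^1X$. Its value at $t$ is therefore at most the right derivative of $\int_{m'}^1X^\st$. That is,
\[
P_1(t,m')\leq P_1^\st(t,m')\qquad\text{for all }m'.
\]
For $m'=m_\pm$, this and \eqref{conelimit} force $P(t,m_\pm)=P(0,m_\pm)$. So the mean of $U(t)$ on the cluster is $\bar U$. For $m'=m$ we obtain $|P_\perp(t,m)-P_\perp(0,m)|\leq\mu D_1$. Consequently
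\[
\Big|\int_{m_-}^m\big(U_\perp(t)-\bar U_\perp\big)\Big|=\big|D_\perp-\big(P_\perp(t,m)-P_\perp(0,m)\big)\big|\geq e .
\]
We conclude by the Cauchy--Schwarz inequality and \eqref{jensen}.

\medskip
\noindent{\bf Proof of (ii).} Define $m_*$ by $X^0(m_*)=x_*$. For $t>t_*$ the function $X^0+tU_1^0$ is strictly decreasing near $m_*$, so $m_*$ lies in a cluster $(m_-,m_+)$. This cluster shrinks to $m_*$ as $t\downarrow t_*$, because $X^\st(t_*)=X^0+t_*U_1^0$ is strictly increasing.

Let $\bar x$ be the mean of $X^0$ on the cluster. Choose $m$ with $X^0(m)=\bar x$, and put $I=\int_{m_-}^m(\bar x-X^0)$. Since $\rho^0$ is continuous and positive at $x_*$, we have $I\geq c\,(m_+-m_-)^2$. A first order expansion of $u^0$ in \eqref{defD} gives
\[
D(t,m)=-\big(\partial_xu^0(x_*)+o(1)\big)\,I\qquad\text{as }t\downarrow t_* .
\]
Thus $|D_\perp|>\mu D_1$ for $t$ close to $t_*$.

\medskip
\noindent{\bf Proof of (iii).} For $t\geq1$ the function $X^0+tU_1^0=(1-t)X^0$ is nonincreasing. There is thus a single cluster, and its velocity is zero. At the kinetic level, Theorem \ref{coulomb} gives, uniformly in $t$,
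\begin{equation}\label{lower}
(\mu P_{\eps,1}+P_{\eps,2})(t,\tfrac12)\geq(\gamma-\mu)\int_{1/2}^1X^0-o(1).
\end{equation}
It remains to note that $|P_\eps|^2\leq\iint|v|^2f_\eps$, and that $|P|^2\leq\iint|v|^2f$ by \eqref{jensen}. \qed

\subsection{Proof of Theorem \ref{ring}}

The constants in this proof do not depend on $R$ or $\eps$. Let $Y(m)=\int_m^1(X^0-R)$. This function is concave, positive on $(0,1)$, and independent of $R$.

\medskip
\noindent{\bf Step 1: The sticky flow.} As long as $X\geq R/2$, we have $|U_2|\leq4\gamma$, and so $U_2^2/X=O(1/R)$. For $R$ large it follows that $|X-R|\leq C$ on $[0,3]$.

Suppose that $m\in(0,1)$ belongs to no cluster at time $t$. Then it belonged to none before. The mean of $X(t)$ on $(m,1)$ minus its mean on $(0,m)$ is then
\[
(1-t)\,\frac{Y(m)}{m(1-m)}+O(1/R).
\]
By concavity $Y(m)\geq2Y(\frac12)\,m(1-m)$. For $t\geq2$ and $R$ large this difference is negative, which is impossible.

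On $[2,3]$ there is therefore a single cluster, of radius $X(t)$. Its velocity satisfies $U_1=O(1/R)$ and $XU_2=\gamma\int x(x-R)\rho^0=O(1)$. Since $X''=U_2^2/X$,
\begin{equation}\label{virialst}
(X^2/2)''=U_1^2+U_2^2=O(R^{-2})\qquad\text{on }[2,3].
\end{equation}

\medskip
\noindent{\bf Step 2: The gas.} Let $\psi(x)=x^2/2$ for $x\leq2R$, and extend it affinely to a $C^1$ function. The test functions $\psi(x)$ and $\psi'(x)v_1$ are collision invariants, so
\[
\frac{d^2}{dt^2}\int\psi\rho_\eps=\iint\Big(\psi''v_1^2+\frac{\psi'}x\,v_2^2\Big)f_\eps\geq\iint\chi\,(v_1^2+v_2^2)f_\eps\geq(P_{\eps,1}^2+P_{\eps,2}^2)(t,\tfrac12).
\]
As in \eqref{lower}, Theorem \ref{coulomb} gives, on $[0,3]$,
\[
(\mu P_{\eps,1}+P_{\eps,2})(t,\tfrac12)\geq(\gamma-\mu)\,Y(\tfrac12)-C/R-o(1).
\]
For $R$ large and $\eps$ small, the second difference of $\int\psi\rho_\eps$ at the times $2,\frac52,3$ is therefore bounded below by a positive constant.

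The function $\psi$ has linear growth, and for fixed $R$ the second moments of $\rho_\eps$ are bounded. Convergence to a sticky flow at these three times would thus contradict \eqref{virialst} for $R$ large. \qed

\section{Global Solutions: Proof of Proposition \ref{exist}}\label{secexist}

\noindent{\bf Step 1: Local existence.} We use Tartar's transversality method \cite{Tartar}. Norms are in $L^1$, and $T\leq1$. Suppose that $|f(t)\circ S_t|\leq H$ and $|\tilde f(t)\circ S_t|\leq\tilde H$ on $[0,T]$. Two characteristics which cross before time $T$ either have $|g_1|\geq T^{-1/2}$, or start within a distance $\sqrt T$ of each other. Since $b\leq L\min(|g_1|,1)$, formula \eqref{area} gives
\begin{equation}\label{bilinear}
\int_0^T\!\!\iiint b\,|f|\,|\tilde f_*|\leq L\,\|H\|\,[\tilde H]_T,\qquad
[\tilde H]_T=\sqrt T\,\|\tilde H\|+\sup_{x_0}\iint_{|x-x_0|\leq\sqrt T}\tilde H .
\end{equation}
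Note that $[\tilde H]_T\leq2\|\tilde H\|$, and that $[f^0]_T\to0$ as $T\to0$.

Replace $\Q(f,f)$ by $\Q^+(f_+,f_+)-f\,(b*_vf_+)$, where $\Q^+$ is the gain term. Consider the Duhamel map on the set
\[
\big\|\sup_t|f(t)\circ S_t-f^0|\,\big\|\leq r\leq1 .
\]
By \eqref{bilinear}, its image lies in the similar set of radius $CL\eps^{-1}([f^0]_T+r^2)$, and its Lipschitz constant is at most $CL\eps^{-1}([f^0]_T+r)$. It is thus a contraction if $r$, and then $T$, are small. The fixed point is nonnegative, since along each characteristic it solves a linear equation with a nonnegative source.

Because $|v'|^2\leq|v|^2+|v_*|^2$, the same estimate bounds the iterates in the norm with weight $1+|v|^2$. The weighted collision integral is therefore finite, and \eqref{energy} holds with equality when $E$ is the initial energy.

Continue the solution to a maximal interval $[0,T_*)$, and suppose that $T_*<\infty$. We show that the number of collisions on $[0,T_*)$ is finite. Then $f(t)$ converges in $L^1$ as $t\to T_*$, the limit satisfies \eqref{energy} by Fatou's lemma, and the solution can be continued. This is a contradiction.

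\medskip
\noindent{\bf Step 2: Velocity intervals with little mass.} We count the velocity jumps $v\to v'$ with the measure $\eps^{-1}b\,ff_*$. For an interval $I$, let $n_I(t_1,t_2)$ be the amount of jumps during $(t_1,t_2)$ with $v_1'\in I$. Let $\nu_t$ be the law of $v_1$ under $f(t)$.

Fix $\lambda>0$. By \eqref{energy} there is $t_0<T_*$ such that the jumps after $t_0$ with $|g|\geq\lambda$ amount to at most $1$. Let $I$ be a half-line, or an interval of length at least $2\lambda$. We claim that, for $t_0<t_2<T_*$,
\begin{equation}\label{boot}
\nu_{t_2}(I)<e^{-6L/\eps}\quad\Longrightarrow\quad n_I(t_0,t_2)<1 .
\end{equation}

Consider a line $x=x_0+\xi t$ with $\xi\in I$, during a time interval $(t_1,t_2)$ with $t_1\geq t_0$. Let $J_+$ and $J_-$ be the amounts of jumps in which $v_1$ passes $\xi$ upwards and downwards. Then $|J_+-J_-|\leq1$. The mass moving towards the line decreases with each crossing of the line, and it can increase only through these jumps. Hence
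\[
\int_{t_1}^{t_2}\!\!\int|v_1-\xi|\,f(t,x_0+\xi t,v)\,dv\,dt\leq1+J_++J_-\leq2+2\min(J_+,J_-).
\]
One of the intervals $[\xi,\xi+\lambda]$ and $[\xi-\lambda,\xi]$ is contained in $I$. A jump across $\xi$ in that direction either ends in $I$ or has $|g|\geq\lambda$. So $\min(J_+,J_-)\leq n_I(t_1,t_2)+1$.

The collision frequency integrated along the line is thus at most $L\eps^{-1}(4+2n_I(t_1,t_2))$. Duhamel's formula gives
\[
\nu_{t_2}(I)\geq n_I(t_1,t_2)\,\exp\Big(-\frac L\eps\big(4+2n_I(t_1,t_2)\big)\Big).
\]
Under the hypothesis of \eqref{boot}, the continuous function $t_1\mapsto n_I(t_1,t_2)$ never takes the value $1$. It vanishes at $t_1=t_2$, which proves \eqref{boot}.

\medskip
\noindent{\bf Step 3: No collapse.} By \eqref{energy}, the measures $\nu_t$ are tight, and $\int\psi\,d\nu_t$ has bounded variation for $\psi\in C_b^2$. So $\nu_t$ converges weakly to some $\nu$ as $t\to T_*$.

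Given $\xi_0\in\R$, choose $\lambda$ such that $\nu((\xi_0,\xi_0+3\lambda])<e^{-6L/\eps}$. For $0<\lambda'\leq\lambda$, the closed interval $I=[\xi_0+\lambda',\xi_0+3\lambda]$ satisfies the hypothesis of \eqref{boot} for all $t_2$ close to $T_*$. Thus $n_I(t_0,T_*)\leq1$, with $t_0$ independent of $\lambda'$. We let $\lambda'\to0$, and argue in the same way to the left of $\xi_0$. The jumps with $v_1'=\xi_0$ have measure zero, because $\Q^+$ is a function.

Every $\xi_0$ therefore has a neighbourhood in which only a finite amount of jumps end. By \eqref{boot} the same is true of the half-lines $\{\pm v_1\geq\xi_0\}$ for $\xi_0$ large. By compactness the total number of collisions on $[0,T_*)$ is finite. \qed

\end{document}
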